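\documentclass[12pt,a4paper]{amsart}

\usepackage{amsmath,amsfonts,amssymb}
\usepackage[hmargin=2cm,vmargin=2cm]{geometry}
\usepackage{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\cG}{\mathcal G}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\bt}{\mathbf t}
\newcommand{\bn}{\mathbf n}
\newcommand{\hv}{\widehat v}
\newcommand{\hU}{\widehat U}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\im}{\mathrm{i}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\def\d{\partial}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\numberwithin{equation}{section}

\begin{document}

\title{Legendre transformations, null maps, and isometric embeddings of flat tori}
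\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In this paper we prove that every flat torus of dimension $n$ has a smooth isometric embedding into $\R^{2n}$. By a theorem of Tompkins, the dimension $2n$ cannot be lowered for any flat torus. We encode isometric immersions as null maps into a pseudo-Euclidean space and apply to them the Legendre transformations of the theory of F-manifolds. A closed loop of such transformations has a holonomy, and this holonomy shears the period lattice in a prescribed way at no cost in codimension.
\end{abstract}


\maketitle

\tableofcontents

\section*{Introduction}

Flat tori are the simplest closed Riemannian manifolds, and they are a basic test case for the problem of finding the smallest Euclidean space that contains a given metric. In the class $C^1$ the theorem of Nash and Kuiper \cite{Nas54,Kui55} embeds every flat $n$-torus into $\R^{n+1}$. For smooth maps curvature is an obstruction. Tompkins \cite{Tom39} proved that a closed flat $n$-manifold has no smooth isometric immersion into $\R^{2n-1}$ (see also \cite{CK52}). His bound is attained by the products of $n$ plane curves. These products, however, are the tori $\R^n/\Lambda$ with a \emph{rectangular} lattice $\Lambda$. They depend on $n$ parameters, while flat tori depend on $n(n+1)/2$ parameters. So one is led to ask whether \emph{every} flat $n$-torus can be isometrically immersed, or even embedded, into $\R^{2n}$.

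For $n=2$ the answer is positive: Pinkall \cite{Pin85} realized every flat $2$-torus, up to scale, as a Hopf torus in $S^3$. Flat tori in $S^3$ and $\R^4$ were studied further in \cite{Kit88,GM10}, and the local theory of flat $n$-dimensional submanifolds of $\R^{2n}$ goes back to Cartan \cite{Car19}. For $n\ge 3$ one can take products of the above examples and pass to finite coverings. This gives a dense set of flat tori immersed in $\R^{2n}$, but a set of measure zero. For an arbitrary lattice, writing the metric as a positive combination of the squares of $n(n+1)/2$ integral one-forms gives a homogeneous immersion into $\R^{n(n+1)}$. The general embedding theorems of Gromov \cite{Gro86} and G\"unther \cite{Gun91}, which sharpen that of Nash \cite{Nas56}, need about $n^2/2$ dimensions. We refer to \cite{Gro86,Gro17} for the background. To our knowledge the question has remained open for every $n\ge3$, and no bound growing more slowly than $n^2$ was known. Note that for $n\ge4$ the problem is overdetermined: there are $n(n+1)/2$ equations for $2n$ functions.

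We answer the question in all dimensions:
\begin{quote}
\emph{Every flat $n$-torus has a $C^\infty$ isometric embedding into $\R^{2n}$.}
\end{quote}
This is Theorem~\ref{thm:main}. Together with the result of Tompkins it shows that the smallest possible dimension is exactly $2n$ for each flat $n$-torus, both for immersions and for embeddings.

The main tool comes from the theory of F-manifolds. Legendre transformations were introduced by Dubrovin \cite{Dub96} and generalized by Strachan and Stedman \cite{SS17}. Arsie, Buryak, Lorenzoni, and Rossi \cite[Section 6]{ABLR} extended them to Riemannian F-manifolds. In canonical coordinates such a transformation is generated by a solution $X$ of the linear system
\begin{equation}\label{eq:legendre}\tag{L}
\d_jX^i=\Gamma^i_{ij}(X^j-X^i),\qquad i\ne j.
\end{equation}
It multiplies the Lam\'e coefficients by the functions $X^i$ and preserves the rotation coefficients, so it is a Combescure transformation. It thus produces new solutions of a nonlinear overdetermined system from solutions of a linear one.

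We apply this idea to isometric immersions, written as null maps into a space of signature $(2n,n)$. A single transformation does not change the period lattice. However, it can be carried out gradually along a new coordinate, and this produces a null map with one more variable. If we go around a triangle of transformations, we come back to the original map translated by a vector, the holonomy of the loop. The result is a torus of one dimension more, whose lattice is sheared by this vector.

The paper has two parts. In the first one we introduce null maps (Section~\ref{sec:null}) and compute the holonomy of a loop (Section~\ref{sec:loops}). In the second one we embed an open set of flat tori, which already gives immersions of all of them (Section~\ref{sec:graphs}), and then we remove the self-intersections (Section~\ref{sec:embeddings}).

Let us indicate the other ideas that we borrow. Regarding a pair of isometric submanifolds as one null submanifold is classical in the theory of bendings, as are Combescure transformations (see \cite{Dar}). The shear of a lattice appears as a holonomy already in Pinkall's construction, and the translation produced by a cycle of shapes is a geometric phase in the sense of \cite{SW89}. The formula of Section~\ref{sec:loops} is built on Eichler transformations \cite{Eic52}. The hypersurface in Lemma~\ref{lem:ribbon} is a higher-dimensional rectifying developable, and the argument of Lemma~\ref{lem:basis} is that of \cite{SVC11,CSC13}. Apart from the lower bound of Tompkins, the paper is self-contained.

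\section{Null maps and Legendre transformations}\label{sec:null}

All maps are of class $C^\infty$, and there is no summation over repeated indices. We denote by $e_1,\dots,e_d$ the standard basis of $\R^d$. For a closed $\Z^d$-periodic one-form on $\R^d$, the symbol $\oint_i$ stands for its integral from a point $x$ to $x+e_i$. We put
\[
E_d:=\R^d\oplus\R^d\oplus\R^d,\qquad \la(b,w,z),(b',w',z')\ra:=b\cdot b'+w\cdot w'-z\cdot z',
\]
and we identify $E_{d+1}$ with the orthogonal sum $E_d\oplus E_1$.

\subsection{From null maps to flat submanifolds}

\begin{definition}\label{def:null}
A map $u=(b,w,z)\colon\R^d\to E_d$ is called \emph{null} if $\la\d_iu,\d_ju\ra=0$ for all $i,j$, that is, if
\begin{equation}\label{eq:null}
|db|^2+|dw|^2=|dz|^2 .
\end{equation}
It is called \emph{periodic}, with \emph{periods} $\lambda_1,\dots,\lambda_d$, if these vectors form a basis of $\R^d$ and
\[
u(x+e_i)=u(x)+(e_i,0,\lambda_i),\qquad i=1,\dots,d.
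\]
A periodic null map is called a \emph{flat graph} if, for all $i$,
\begin{enumerate}
\item $db$ is invertible and $|b_i(x)-x_i|<\frac18$ at every point,
\item $w_i(x)=0$ unless $x_i\in[\frac14,\frac34]+\Z$.
\end{enumerate}
\end{definition}

\begin{lemma}\label{lem:graph}
Let $u=(b,w,z)$ be a flat graph. Then $b$ and $z$ are diffeomorphisms of $\R^d$, the map $(b,w)\circ z^{-1}\colon\R^d\to\R^{2d}$ is isometric, and $w_i=0$ unless $b_i\in[\frac18,\frac78]+\Z$.
\end{lemma}
\begin{proof}
By \eqref{eq:null}, $dz$ is invertible together with $db$. Each of the maps $b$ and $z$ differs from an invertible linear map by a periodic map. Hence it is a proper local diffeomorphism of $\R^d$, and so a diffeomorphism. The other claims follow from \eqref{eq:null} and from conditions (1) and (2).
\end{proof}

The purpose of condition (2) is the following. We will later bend the $b_i$-axis into a closed plane curve which is straight wherever $w_i\neq0$. The coordinate $w_i$ can then be placed along the normal of this curve, so it does not require an additional dimension.

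\subsection{The Legendre transformation for null maps}

\begin{definition}
Let $u\colon\R^d\to E_d$ be a periodic null map. A \emph{Legendre deformation} of $u$ is a $\Z^d$-periodic map $v\colon\R^d\to E_d$ such that
\[
\d_iv=X^i\,\d_iu,\qquad i=1,\dots,d,
\]
for some smooth $\Z^d$-periodic functions $X^i$, called the \emph{coefficients} of $v$.
\end{definition}

Legendre deformations form a vector space, which contains the constant maps.

\begin{lemma}\label{lem:closed}
Let $v,v'$ be Legendre deformations of $u$. Then $u+v$ is a periodic null map with the same periods as $u$, and the one-forms $\la v,du\ra$ and $\la v,dv'\ra$ are periodic and closed.
\end{lemma}
\begin{proof}
All first derivatives of $u$, $v$, and $v'$ lie in the span of $\d_1u,\dots,\d_du$, on which the scalar product vanishes.
\end{proof}

\begin{remark}
Suppose that $u$ is an immersion and that the coordinates are conjugate, i.e. $\d_i\d_ju=\Gamma^i_{ij}\d_iu+\Gamma^j_{ij}\d_ju$ for $i\ne j$. Then the form $\sum_iX^i\d_iu\,dx_i$ is closed if and only if $X$ satisfies \eqref{eq:legendre}. The passage from $u$ to $u+v$ keeps the coordinate directions and multiplies the coordinate vectors by $1+X^i$. It is therefore the counterpart of the Legendre transformation of \cite{ABLR} generated by the vector field $e+X$, where $e$ is the unit of the semisimple product.
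\end{remark}

\subsection{An example: null curves}

For a function $W$ of one variable consider the null curve
\begin{equation}\label{eq:mu}
\mu(x):=(x,W(x),Z(x))\in E_1,\qquad Z(x):=\int_0^x\sqrt{1+W'(s)^2}\,ds .
\end{equation}

\begin{lemma}\label{lem:curve}
Let $I$ be an open interval on which $W''\ne0$. There exist maps $p,q\colon\R\to E_1$ with compact support in $I$ such that $p'$ and $q'$ are multiples of $\mu'$ by smooth functions and $\int\la q,dp\ra=1$.
\end{lemma}
\begin{proof}
On $I$ we can use $\alpha=\arctan W'$ as a coordinate. Then $\mu'=Z'\nu$, where $\nu=(\cos\alpha,\sin\alpha,1)$. For a function $h(\alpha)$ with compact support put
\[
r_h:=h_{\alpha\alpha}\,\nu-h_\alpha\,\nu_\alpha+(0,0,h).
\]
Since $\nu+\nu_{\alpha\alpha}=(0,0,1)$, we have $dr_h=(h_{\alpha\alpha\alpha}+h_\alpha)\nu\,d\alpha$. Moreover, $\la r_h,\nu\ra=-h$. Choose $g\ne0$ with compact support and let $h:=g_{\alpha\alpha\alpha}+g_\alpha$, which is not identically zero. Then $\int\la r_h,dr_g\ra=-\int h^2d\alpha\neq0$. We take $p=r_g$, and for $q$ a suitable constant multiple of $r_h$.
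\end{proof}

\section{Closed loops of Legendre transformations}\label{sec:loops}

We fix the following data for the rest of the paper:
\begin{itemize}
\item disjoint closed intervals $J_0,\dots,J_4\subset(\frac14,\frac34)$, numbered from left to right;
\item functions $W_j$ with support in the interior of $J_j$ and with $\int\big(\sqrt{1+W_j'^2}-1\big)dx=1$;
\item for $j=1,2,3$, functions $\chi_j$ with support in $J_j$, equal to $1$ near the support of $W_j$.
\end{itemize}
For $\vartheta>0$ let $\mu$ be the null curve \eqref{eq:mu} with $W=W_0+W_1+W_2+W_3+\vartheta W_4$, and put $L(\vartheta):=Z(1)$. The function $L$ is continuous and strictly increasing, and $L(1)=6$. Finally, let
\[
k:=(1,0,1)\in E_1,\qquad t_j(x):=\int_0^x\Big(\sqrt{1+W_j'(s)^2}-1\Big)ds,\quad j=1,2,3.
\]
The vector $k$ is null, and $\mu'=k$ outside the supports of the functions $W_j$. The function $t_j$ equals $0$ to the left of $J_j$ and $1$ to the right of $J_j$, and
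\begin{equation}\label{eq:tj}
t_j'=-\la\mu',k\ra\qquad\text{on }J_j .
\end{equation}

\subsection{From a loop of Legendre transformations to a null map}

Let $u\colon\R^d\to E_d$ be a periodic null map with periods $\lambda_1,\dots,\lambda_d$, and let $p,q$ be Legendre deformations of $u$. Starting from $u_0:=u$ we define successively
\[
v_1:=p+(0,0,\zeta_1),\quad v_2:=q+(0,0,\zeta_2),\quad v_3:=-p-q+(0,0,\zeta_3),\qquad u_j:=u_{j-1}+v_j,
\]
where the constant vectors $\zeta_j\in\R^d$ are determined by the conditions
\begin{equation}\label{eq:exact}
\oint_i\la v_j,du_{j-1}\ra=0,\qquad i=1,\dots,d.
\end{equation}
These conditions have a unique solution, because $\oint_i\la(0,0,\zeta_j),du_{j-1}\ra=-\zeta_j\cdot\lambda_i$ and the periods form a basis. By Lemma~\ref{lem:closed} and \eqref{eq:exact}, there are \emph{periodic} functions $\Phi_j$ on $\R^d$ with
\[
d\Phi_j=\la v_j,du_{j-1}\ra,\qquad\Phi_j(0)=0.
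\]
For $y\in\R^d$ and $x\in[0,1]$ we put
\begin{align}
\Psi(y,x)&:=\sum_{j=1}^3\chi_j(x)\Big(\Phi_j(y)+\tfrac12t_j(x)\la v_j(y),v_j(y)\ra\Big),\notag\\
U(y,x)&:=\Big(u(y)+\sum_{j=1}^3t_j(x)v_j(y),\ \mu(x)+\Psi(y,x)\,k\Big)\in E_d\oplus E_1.\label{eq:U}
\end{align}

\begin{theorem}\label{thm:loop}
The map \eqref{eq:U} extends to a periodic null map $U\colon\R^{d+1}\to E_{d+1}$. Near $x=0$ it equals $(u(y),(x,0,x))$. Its periods are $(\lambda_1,0),\dots,(\lambda_d,0)$ and $(\zeta,L(\vartheta))$, where $\zeta\in\R^d$ is given by
\begin{equation}\label{eq:holonomy}
\zeta\cdot\lambda_i=\oint_i\la q,dp\ra,\qquad i=1,\dots,d .
\end{equation}
\end{theorem}
\begin{proof}
Let us prove that $U$ is null. Denote by $X^i_j$ the coefficients of $v_j$, write $\d_i=\d/\d y_i$, and put
\[
\xi_i:=\d_i\Big(u+\sum_jt_jv_j\Big)=\Big(1+\sum_jt_jX^i_j\Big)\d_iu .
\]
For $x\in J_j$ we have $\xi_i=\d_iu_{j-1}+t_j\d_iv_j$, and hence $\d_i\Psi=\chi_j\la v_j,\xi_i\ra$. Therefore, for all $x\in[0,1]$,
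\begin{equation}\label{eq:diU}
\d_iU=\Big(\xi_i,\ \sum_j\chi_j\la v_j,\xi_i\ra\,k\Big).
\end{equation}
Since $u$ is null and $\la k,k\ra=0$, we get $\la\d_iU,\d_lU\ra=0$. To treat $\d_xU$ we distinguish three cases.
\begin{itemize}
\item Let $x\notin J_1\cup J_2\cup J_3$. Then $\d_xU=(0,\mu')$ and $\d_iU=(\xi_i,0)$. So $\d_xU$ is null and orthogonal to $\d_iU$.
\item Let $x\in J_j$, $j\in\{1,2,3\}$, lie outside the support of $W_j$. Then $\mu'=k$ and $t_j'=0$, so
\begin{equation}\label{eq:dxU}
\d_xU=\big(0,(1+\d_x\Psi)k\big).
\end{equation}
This vector is null and orthogonal to \eqref{eq:diU}.
\item Let $x$ lie in the support of $W_j$, $j\in\{1,2,3\}$. Then $\chi_j=1$ near $x$, so
\[
\d_xU=\Big(t_j'v_j,\ \mu'+\tfrac12t_j'\la v_j,v_j\ra k\Big).
\]
Using \eqref{eq:tj} we obtain
\[
\la\d_xU,\d_xU\ra=t_j'\la v_j,v_j\ra\big(t_j'+\la\mu',k\ra\big)=0,\qquad
\la\d_xU,\d_iU\ra=\la v_j,\xi_i\ra\big(t_j'+\la\mu',k\ra\big)=0 .
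\]
\end{itemize}

Let us now find the periods. The maps $v_j$ and the function $\Psi$ are periodic in $y$, which gives the periods $(\lambda_i,0)$. Put $\zeta:=\zeta_1+\zeta_2+\zeta_3$, so that $v_1+v_2+v_3=(0,0,\zeta)$. Then
\[
U=\big(u,(x,0,x)\big)\ \text{ near }x=0,\qquad U=\big(u+(0,0,\zeta),(x,0,x-1+L(\vartheta))\big)\ \text{ near }x=1 .
\]
Hence $U$ extends smoothly by the rule $U(y,x+1)=U(y,x)+\big((0,0,\zeta),(1,0,L(\vartheta))\big)$. Finally, adding the three conditions \eqref{eq:exact} we get
\begin{align*}
\zeta\cdot\lambda_i&=\oint_i\Big(\la p,du\ra+\la q,du+dp\ra-\la p+q,du+dp+dq\ra\Big)\\
&=\oint_i\la q,dp\ra-\frac12\oint_i d\la p+q,p+q\ra=\oint_i\la q,dp\ra,
\end{align*}
as required.
\end{proof}

\begin{remark}
On the support of $W_j$, the vectors $\d_iU$ and $\d_xU$ are the images of $\xi_i$ and $\mu'$ under the Eichler transformation
\[
\xi\mapsto\xi+\la v_j,\xi\ra k-\la k,\xi\ra v_j-\tfrac12\la v_j,v_j\ra\la k,\xi\ra k,
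\]
which is an isometry of $E_{d+1}$. This explains why $U$ is null.
\end{remark}

\subsection{Extension of the remaining Legendre deformations}

To repeat the construction we need Legendre deformations of $U$. Those that do not interact with $p$ and $q$ are inherited from $u$.

\begin{proposition}\label{prop:extension}
Suppose that the functions $1+\sum_jt_jX^i_j$, $i=1,\dots,d$, and $1+\d_x\Psi$ vanish nowhere. Let $v$ be a Legendre deformation of $u$ with $\la p,dv\ra=\la q,dv\ra=0$. Then
\[
\hv(y,x):=\Big(v(y),\ \sum_{j=1}^3\chi_j(x)\big\la(0,0,\zeta_j),v(y)\big\ra\,k\Big),\qquad x\in[0,1],
\]
extended periodically in $x$, is a Legendre deformation of $U$. For two such deformations $v,v'$ we have $\la\hv,d\hv'\ra=\la v,dv'\ra$.
\end{proposition}
\begin{proof}
Let $Y^i$ be the coefficients of $v$. By assumption $\la(0,0,\zeta_j),\d_iv\ra=\la v_j,\d_iv\ra$. Comparing with \eqref{eq:diU} we find
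\[
\d_i\hv=\Big(\d_iv,\ \sum_j\chi_j\la v_j,\d_iv\ra k\Big)=\frac{Y^i}{1+\sum_jt_jX^i_j}\,\d_iU .
\]
Formula \eqref{eq:dxU} holds wherever some $\chi_j'$ is nonzero. Therefore
\[
\d_x\hv=\frac{\sum_j\chi_j'\la(0,0,\zeta_j),v\ra}{1+\d_x\Psi}\,\d_xU .
\]
The last claim follows from $\la k,k\ra=0$.
\end{proof}

\section{Flat graphs and immersions of flat tori}\label{sec:graphs}

\subsection{From Gram matrices to flat graphs}

\begin{theorem}\label{thm:graphs}
Fix $n\ge1$. For $d=1,\dots,n$ there are open neighbourhoods $\cG_d$ of $36\,\Id$ in the space of positive definite $d\times d$ matrices, and flat graphs $u_G\colon\R^d\to E_d$, $G\in\cG_d$, with the following properties.
\begin{itemize}
\item[1.] The periods of $u_G$ have Gram matrix $G$.
\item[2.] Let $G\in\cG_{d+1}$ and let $G'$ be its upper left $d\times d$ block. Then $G'\in\cG_d$, and near $x=0$ we have $u_G(y,x)=(u_{G'}(y),(x,0,x))$. If $\lambda_i$ are the periods of $u_{G'}$, then the periods of $u_G$ are $(\lambda_1,0),\dots,(\lambda_d,0),(\zeta,L)$ for some $\zeta\in\R^d$ and $L>0$.
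\end{itemize}
\end{theorem}
\begin{proof}
We use induction on $d$. Along with $u_G$ we construct pairs $(p_{ij},q_{ij})$, $1\le i\le d<j\le n$, of Legendre deformations of $u_G$, in such a way that the following conditions hold.
\begin{itemize}
\item[(a)] If $v$ and $v'$ belong to different pairs, then $\la v,dv'\ra=0$.
\item[(b)] We have $\oint_l\la q_{ij},dp_{ij}\ra=\delta_{il}$ for $l=1,\dots,d$.
\item[(c)] The $w_l$-components of $p_{ij}$ and $q_{ij}$ vanish unless the $l$-th coordinate lies in $[\frac14,\frac34]+\Z$.
\item[(d)] The maps $u_G,p_{ij},q_{ij}$ and the coefficients of $p_{ij},q_{ij}$ depend continuously on $G$, in the $C^\infty$ topology on compact sets. For $G=36\,\Id$ the $b$-component of $u_G$ is the identity.
\end{itemize}
We start from $d=0$, where there is nothing to construct.

Suppose that the data are given for some $d<n$. Let $G$ be a $(d+1)\times(d+1)$ matrix close to $36\,\Id$, with upper left block $G'$. Put $u:=u_{G'}$ and $\eta_i:=G_{i,d+1}$, and define
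\[
p:=\sum_{i=1}^d\operatorname{sgn}(\eta_i)\sqrt{|\eta_i|}\;p_{i,d+1},\qquad q:=\sum_{i=1}^d\sqrt{|\eta_i|}\;q_{i,d+1}.
\]
By (a) and (b) we have $\oint_i\la q,dp\ra=\eta_i$. Let $\zeta$ be given by \eqref{eq:holonomy}, and choose $\vartheta$ close to $1$ with $|\zeta|^2+L(\vartheta)^2=G_{d+1,d+1}$. We define $u_G$ as the map $U$ of Theorem~\ref{thm:loop}. Properties 1 and 2 then hold.

Let us check that $U$ is a flat graph. Condition (2) of Definition~\ref{def:null} follows from (c) and from formula \eqref{eq:U}, since the $w$-components of $k$ and of $(0,0,\zeta_j)$ are zero. All ingredients of \eqref{eq:U} depend continuously on $G$. For $G=36\,\Id$ we have $p=q=0$, so $v_j=0$, $\Psi=0$, and the $b$-component of $U$ is the identity. Hence there is a neighbourhood $\cG_{d+1}$ of $36\,\Id$ on which condition (1) holds and the two nonvanishing assumptions of Proposition~\ref{prop:extension} are satisfied.

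It remains to construct the new pairs. For $i\le d$ and $j>d+1$ we take the extensions $\widehat p_{ij},\widehat q_{ij}$ of Proposition~\ref{prop:extension}, which applies by (a). For $i=d+1$ we choose disjoint intervals $I_j\subset J_0$, $d+1<j\le n$, on which $W_0''\ne0$. Lemma~\ref{lem:curve} gives a pair of maps $\R\to E_1$ supported in $I_j$. We extend them periodically in $x$ and regard them as maps to $0\oplus E_1$. Since $U=(u(y),\mu(x))$ for $x\in J_0$, they are Legendre deformations of $U$.

Pairs with $i=d+1$ have disjoint supports, and over $J_0$ the extended deformations take values in $E_d\oplus0$. Together with the identity $\la\hv,d\hv'\ra=\la v,dv'\ra$, this gives (a) and (b). Conditions (c) and (d) are clear from the formulas.
\end{proof}

\subsection{From flat graphs to flat tori}

For a periodic null map $u$ and an integer $N\ge1$ we write
\[
u^N(x):=\tfrac1Nu(Nx).
\]
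This is a periodic null map with the same periods. If $u$ is a flat graph, then the components of $u^N$ satisfy $|w|=O(1/N)$, and $w_i=0$ unless $Nb_i\in[\frac18,\frac78]+\Z$. The next lemma provides the curves that close up the $b_i$-axes. Their symmetry and their small size will be used in Section~\ref{sec:embeddings}.

\begin{lemma}\label{lem:roll}
Let $m\ge2$ be an integer and let $R>0$. For every sufficiently large multiple $N$ of $m$ there is a map $C_N\colon\R/\Z\times[-\frac RN,\frac RN]\to\C$ such that
\begin{itemize}
\item[1.] $C_N$ is injective and $|C_N|<1/m$;
\item[2.] $C_N(b+\frac1m,w)=e^{2\pi\im/m}C_N(b,w)$;
\item[3.] $|dC_N|^2=db^2+dw^2$ at every point where $w=0$ or $Nb\in[\frac18,\frac78]+\Z$.
\end{itemize}
\end{lemma}
\begin{proof}
Consider the embedded curve given in polar coordinates by $r=r_0(2+\cos m\phi)$, where $r_0$ is chosen so that its length is $1$. The length is at least $4mr_0$, so the curve lies in the disc of radius $\frac3{4m}$. Its arc length parametrization $c\colon\R/\Z\to\C$ satisfies $c(b+\frac1m)=e^{2\pi\im/m}c(b)$.

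Fix a function $\psi\colon\R\to\R$ which is constant on $[\frac18,\frac78]$ and satisfies $\psi(s+1)=\psi(s)+1$. Define $c_N$ by
\[
c_N'(b)=c'\big(\psi(Nb)/N\big),\qquad c_N(\tfrac1m)=e^{2\pi\im/m}c_N(0).
\]
Since $m$ divides $N$, we have $c_N(b+\frac1m)=e^{2\pi\im/m}c_N(b)$ for all $b$. In particular, $c_N$ is a closed curve with unit speed. Moreover, $c_N\to c$ in $C^1$, the second derivatives $c_N''$ are uniformly bounded, and $c_N''(b)=0$ if $Nb\in[\frac18,\frac78]+\Z$. Put
\[
C_N(b,w):=c_N(b)+\im w\,c_N'(b).
\]
Properties 2 and 3 are immediate, and the bound in property 1 holds for large $N$.

Suppose that $C_N(b,w)=C_N(b_*,w_*)$. Since $c$ is an embedding and $C_N\to c$ uniformly, we can choose representatives with $b_*-b=o(1)$ as $N\to\infty$. Taking the scalar product with $c_N'(b)$ we obtain
\[
0=(b_*-b)+O\big(|b_*-b|^2\big)+O\big(|w_*|\,|b_*-b|\big).
\]
For large $N$ this forces $b_*=b$, and then $w_*=w$.
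\end{proof}

\begin{corollary}\label{cor:immersion}
If a lattice $\Lambda\subset\R^n$ has a basis with Gram matrix in $\cG_n$, then $\R^n/\Lambda$ has an isometric embedding into $\R^{2n}$. Every flat $n$-torus has an isometric immersion into $\R^{2n}$.
\end{corollary}
\begin{proof}
Let $G\in\cG_n$, let $(b,w,z)=u_G^N$, and take $m=2$ and $N$ large and even. By Lemmas~\ref{lem:graph} and~\ref{lem:roll}, the map $\big(C_N(b_1,w_1),\dots,C_N(b_n,w_n)\big)\circ z^{-1}$ is isometric and induces an injective map $\R^n/\Lambda\to\C^n$.

Now let $\Lambda=A\Z^n$ be arbitrary, and let $M_s$ be an integer matrix whose entries differ from those of $sA$ by at most $1$. Then $\Lambda\subset AM_s^{-1}\Z^n$, and $sAM_s^{-1}\to\Id$ as $s\to\infty$. So, after rescaling, $\R^n/\Lambda$ covers a torus of the first kind.
\end{proof}

\section{Embeddings of flat tori}\label{sec:embeddings}

The immersions of Corollary~\ref{cor:immersion} factor through coverings. To avoid this we regard the torus as a bundle over a circle, with a fibre to which Theorem~\ref{thm:graphs} applies. The monodromy of this bundle is a translation of the fibre. We realize a rational approximation of it by a rotation of the ambient space, and the small remainder by loops of Legendre transformations.

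\begin{theorem}\label{thm:main}
For every lattice $\Lambda\subset\R^n$, the flat torus $\R^n/\Lambda$ has a $C^\infty$ isometric embedding into $\R^{2n}$.
\end{theorem}
\begin{proof}
The case $n=1$ is trivial, so let $n\ge2$ and $d:=n-1$. We need two lemmas.

\begin{lemma}\label{lem:basis}
Let $\cU$ be a nonempty open set of positive definite $d\times d$ matrices. Then $\Lambda$ has a basis $\lambda_1,\dots,\lambda_n$ such that a positive multiple of the Gram matrix of $\lambda_1,\dots,\lambda_d$ lies in $\cU$.
\end{lemma}
\begin{proof}
Let $g_1,\dots,g_n$ be a basis of $\Lambda$. By the Gram--Schmidt process, there are vectors $a_1,\dots,a_d$ with Gram matrix in $\cU$ such that $a_i$ lies in the real span of $g_1,\dots,g_i$. For $s>0$, round the coordinates of $sa_i$ in the basis $g$ down to integers, add $g_{i+1}$, and call the result $\lambda_i$. The vectors $g_1,\lambda_1,\dots,\lambda_d$ are obtained from $g_1,\dots,g_n$ by a unitriangular integer matrix, so they form a basis of $\Lambda$. As $s\to\infty$ we have $\lambda_i/s\to a_i$. It remains to take $s$ large and $\lambda_n:=g_1$.
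\end{proof}

For $\theta\in\R^d$ denote by $R_\theta$ the rotation $\operatorname{diag}(e^{2\pi\im\theta_1},\dots,e^{2\pi\im\theta_d})$ of $\C^d$. Let $B_r\subset\C^d$ be the open ball of radius $r$ centred at the origin.

\begin{lemma}\label{lem:ribbon}
For every $\theta^0\in\R^d$ there are a number $a\in(0,1)$ and a neighbourhood $\cV$ of $\theta^0$ with the following property. For all $\theta\in\cV$ and $\ell>0$ there are $r>0$ and a map
\[
f\colon B_r\times\R\times(-r,r)\to\R^{2n},\qquad(Y,x,w)\mapsto f(Y,x,w),
\]
such that
\begin{itemize}
\item[1.] $f$ is invariant under $(Y,x,w)\mapsto(R_\theta Y,x+\ell,w)$ and is injective on the quotient;
\item[2.] $|df|^2=|dY|^2+dx^2+dw^2$ at every point where $w=0$ or $x\in[0,a\ell]+\ell\Z$.
\end{itemize}
\end{lemma}
\begin{proof}
By scaling we may assume that $\ell=2\pi$. For $\theta$ near $\theta^0$ choose numbers $\omega_j\in(2j-1,2j+1)$, $j=1,\dots,d$, which depend continuously on $\theta$ and satisfy $\omega_j\equiv\theta_j\pmod 1$. The numbers $0,\omega_1,\dots,\omega_d$ interlace with $1,3,\dots,2n-1$. Therefore all residues in the expansion
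\begin{equation}\label{eq:residues}
\frac{\prod_{j=1}^n\big(\sigma+(2j-1)^2\big)}{\sigma\prod_{j=1}^d(\sigma+\omega_j^2)}=1+\frac{\rho_0^2}{\sigma}+\sum_{j=1}^d\frac{\rho_j^2}{\sigma+\omega_j^2}
\end{equation}
are positive, and this defines numbers $\rho_0,\dots,\rho_d>0$.

Write $\R^{2n}$ as an orthogonal sum $\R\bn\oplus\R\bt\oplus\C^d$ with unit vectors $\bn$ and $\bt$, and put $\rho:=\rho_0\bt+(\rho_1,\dots,\rho_d)$. Let $A$ be the skew-symmetric operator on $\bn^\perp$ which kills $\bt$ and acts on $\C^d$ as $\operatorname{diag}(\im\omega_1,\dots,\im\omega_d)$. Define a skew-symmetric operator $K$ on $\R^{2n}$ by
\[
K\bn=-\rho,\qquad KV=AV+(\rho\cdot V)\,\bn\quad\text{for }V\perp\bn .
\]
The Schur complement formula and \eqref{eq:residues} with $\sigma=\kappa^2$ give
\[
\det(\kappa-K)=\det(\kappa-A)\big(\kappa+\rho\cdot(\kappa-A)^{-1}\rho\big)=\prod_{j=1}^n\big(\kappa^2+(2j-1)^2\big).
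\]
Hence $e^{\pi K}=-\Id$.

The vector $\bt$ is not orthogonal to the invariant plane of $K$ with eigenvalues $\pm\im$. Indeed, let $KV=\im V$ with $V\neq0$, and suppose that the $\bt$-component of $V$ vanishes. The $\bt$-component of $KV$ is $-\rho_0$ times the $\bn$-component of $V$, so the latter vanishes too. Then $AV=\im V$, which is impossible because $\omega_j>1$.

For a function $\varphi$ with $\varphi(s+\pi)=\varphi(s)+\pi$ put
\[
O(s):=e^{\varphi(s)K},\qquad\gamma(s):=\int_0^sO(s')\,\bt\,ds'.
\]
Since $O(s+\pi)=-O(s)$, the curve $\gamma$ is $2\pi$-periodic. For $\varphi(s)=s$ it is an embedding of $\R/2\pi\Z$, because its projection to the above plane is a circle traversed once. In the $C^1$ topology, $\gamma$ depends continuously on $\theta$ and on $\varphi\in C^0$. So we can fix $\cV$, $a$, and a function $\varphi$ which is constant on a neighbourhood of $[0,2\pi a]$, in such a way that $\gamma$ is an embedding for all $\theta\in\cV$.

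For $Y\in\C^d$ define
\[
\xi(s,Y):=-\frac{\rho\cdot e^{-\varphi(s)A}Y}{\rho_0},\qquad V:=e^{-\varphi(s)A}Y+\xi\,\bt,\qquad f:=\gamma(s)+O(s)(V+w\,\bn).
\]
Then $\rho\cdot V=0$, so $KV=AV=Ae^{-\varphi A}Y$, and we compute
\begin{equation}\label{eq:df}
df=O(s)\Big(\bt\,d(s+\xi)+e^{-\varphi A}dY+\bn\,dw-\varphi'(s)\,w\,\rho\,ds\Big).
\end{equation}
For small $r$ and $Y\in B_r$ we can use $x:=s+\xi(s,Y)$ as a coordinate in place of $s$. Decreasing $r$, we may assume that $\varphi'(s)=0$ whenever $x\in[0,2\pi a]+2\pi\Z$. Property 2 now follows from \eqref{eq:df}.

We have $e^{2\pi A}=R_\theta$ on $\C^d$. So the substitution $(s,Y)\mapsto(s+2\pi,R_\theta Y)$ preserves $\xi$, $V$, and $f$, and it increases $x$ by $2\pi$. On the quotient, $f$ is injective on the circle $\{Y=0,\,w=0\}$ and is a local diffeomorphism along it. Hence $f$ is injective for small $r$, which proves property 1.
\end{proof}

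We can now construct the embedding.

\smallskip
\emph{Choice of the parameters.} Let $\cU$ be the set of $d\times d$ matrices $G'$ with $\operatorname{diag}(G',36)\in\cG_n$. By Lemma~\ref{lem:basis}, after a rescaling and an orthogonal transformation we may assume that $\Lambda\subset\R^d\oplus\R$ has a basis
\[
(\lambda_1,0),\ \dots,\ (\lambda_d,0),\ (\tau,L),\qquad L>0,
\]
where $\lambda_1,\dots,\lambda_d$ are the periods of the flat graph $u:=u_{G'}$ for some $G'\in\cU$. By Theorem~\ref{thm:graphs} there is $\eps>0$ such that for every $\zeta\in\R^d$ with $|\zeta|<\eps$ there is a flat graph with periods $(\lambda_1,0),\dots,(\lambda_d,0),(\zeta,6)$, which equals $(u(y),(x,0,x))$ near $x=0$. We make the following choices, in this order.
\begin{enumerate}
\item Write $\tau=\sum_i\theta^0_i\lambda_i$, and take $a$ and $\cV$ from Lemma~\ref{lem:ribbon}.
\item Choose a rational number $\delta>0$ so small that $\delta<a\ell$, where $\ell:=L-5\delta$.
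\item Choose a rational point $\theta\in\cV$ so close to $\theta^0$ that $\zeta:=\delta^{-1}\big(\tau-\sum_i\theta_i\lambda_i\big)$ satisfies $|\zeta|<\eps$. Let $U$ be the corresponding flat graph, and let $R$ be a bound for its $w$-components.
\item Take $r$ and $f$ from Lemma~\ref{lem:ribbon} for these $\theta$ and $\ell$.
\item Choose an integer $m\ge2$ with $m\theta\in\Z^d$ and $\sqrt d/m<r$.
\item Choose a multiple $N$ of $m$ with $\delta N\in\Z$, so large that $R/N<r$ and Lemma~\ref{lem:roll} applies.
\end{enumerate}

\smallskip
\emph{A null map with periods $\Lambda$.} For $y\in\R^d$ put
\[
\hU(y,x):=\begin{cases}
U^N(y,x),&0\le x\le\delta,\\[2pt]
\big(u^N(y)+(0,0,\delta\zeta),\ (x,0,x+5\delta)\big),&\delta\le x\le\ell.
\end{cases}
\]
The interval $[0,\delta]$ consists of $\delta N$ periods of length $1/N$, so the two formulas agree near $x=\delta$. Since $N\theta\in\Z^d$, we have $u^N(y+\theta)=u^N(y)+(\theta,0,\sum_i\theta_i\lambda_i)$. Moreover, $\sum_i\theta_i\lambda_i+\delta\zeta=\tau$ and $\ell+5\delta=L$. It follows that $\hU$ extends to a smooth null map $\hU=(b,w,z)\colon\R^n\to E_n$ by the rule
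\[
\hU(y+\theta,x+\ell)=\hU(y,x)+\big((\theta,0,\tau),(\ell,0,L)\big).
\]
Let $\Gamma\subset\R^n$ be the lattice generated by $\Z^d\oplus0$ and $(\theta,\ell)$. The differential $db$ is invertible everywhere. As in Lemma~\ref{lem:graph}, $b$ induces a diffeomorphism of $\R^n/\Gamma$, and $z$ induces a diffeomorphism $\R^n/\Gamma\to\R^n/\Lambda$. The map $w$ is $\Gamma$-periodic, $|w_i|\le R/N$ for all $i$, and
\begin{equation}\label{eq:supports}
\begin{aligned}
&w_i=0\ \text{ unless }\ Nb_i\in[\tfrac18,\tfrac78]+\Z,\qquad i=1,\dots,d,\\
&w_n=0\ \text{ unless }\ b_n\in[0,\delta]+\ell\Z .
\end{aligned}
\end{equation}

\smallskip
\emph{The embedding.} Define $F\colon\R^n\to\R^{2n}$ by
\[
F:=f(Y,b_n,w_n),\qquad Y:=\big(C_N(b_1,w_1),\dots,C_N(b_d,w_d)\big).
\]
This makes sense because $|Y|<\sqrt d/m<r$ and $|w_n|<r$. The map $Y$ is invariant under $\Z^d\oplus0$. Since $m\theta\in\Z^d$, the translation by $(\theta,\ell)$ replaces $(Y,b_n,w_n)$ by $(R_\theta Y,b_n+\ell,w_n)$. Hence $F$ descends to $\R^n/\Gamma$.

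By \eqref{eq:supports} and the inequality $\delta<a\ell$, the metric identities of Lemmas~\ref{lem:roll} and~\ref{lem:ribbon} apply at every point. Together with \eqref{eq:null} they give
\[
|dF|^2=|dY|^2+db_n^2+dw_n^2=|db|^2+|dw|^2=|dz|^2 .
\]
So $F\circ z^{-1}$ is an isometric immersion of $\R^n/\Lambda$.

Finally, suppose that $F$ takes the same value at two points. By Lemma~\ref{lem:ribbon}, after translating one of them by a multiple of $(\theta,\ell)$ we may assume that $Y$ and $b_n$ take the same values at both points. By Lemma~\ref{lem:roll}, the values of $b_1,\dots,b_d$ then agree modulo $\Z$. Since $b$ is injective on $\R^n/\Gamma$, the two points coincide modulo $\Gamma$. Thus $F\circ z^{-1}$ is an injective immersion of a compact manifold, and hence an embedding.
\end{proof}

Tompkins \cite{Tom39} proved that a closed flat $n$-manifold has no smooth isometric immersion into $\R^{2n-1}$. Combining this with Theorem~\ref{thm:main} we obtain the exact answer.

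\begin{corollary}
Let $M$ be a flat torus of dimension $n$. The following conditions are equivalent:
\begin{enumerate}
\item $M$ has a smooth isometric immersion into $\R^D$;
\item $M$ has a smooth isometric embedding into $\R^D$;
\item $D\ge2n$.
\end{enumerate}
\end{corollary}

\begin{remark}
The construction uses cut-off functions, so our embeddings are not real analytic. We do not know whether every flat $n$-torus has a real analytic isometric immersion into $\R^{2n}$ for $n\ge3$. Closed flat manifolds with nontrivial linear holonomy are not covered by our argument either.
\end{remark}

\end{document}
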